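\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Weyl sums cocycle]{Ergodicity of the Weyl sums cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic Weyl sums form a complex valued cocycle over an affine skew product of the torus, the return map of a Heisenberg nilflow. We show that this cocycle is ergodic for every irrational value of the quadratic coefficient. The earlier results of Fayad and of Greschonig, Nerurkar, and Voln\'y concern well approximable values. In particular, for every irrational $\theta$ and almost every $x$, the sums $\sum_{k<n}e^{2\pi i(k^2\theta+2kx)}$ are dense in the plane and equidistribute in the ratio sense. The proof adapts to infinite measure the shearing argument based on the Heisenberg commutation relations.
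\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Motivation.}
Write $e(t):=e^{2\pi it}$ and $\T:=\R/\Z$. Given $\theta\in\R$, the \textit{quadratic Weyl sums}
\[
S_n(x):=\sum_{k=0}^{n-1}e(k^2\theta+2kx),\qquad x\in\T,
\]
describe a walk in the plane with steps of length one. Their size has been studied since Hardy and Littlewood \cite{HL14}, and the nested spirals they trace are known as curlicues \cite{BG88}. We are interested in where the walk goes. Does it return near its starting point, and does it visit every region of the plane?\\

\paragraph*{\bf The cocycle} Consider the maps $T\colon\T^2\to\T^2$ and $F\colon\T^2\times\C\to\T^2\times\C$ given by
\[
T(x,y):=(x+\theta,\ y+2x+\theta),\qquad F(x,y,z):=(T(x,y),\ z+e(y)).
\]
Both preserve Lebesgue measure, and
\begin{equation}\label{eq:iterates}
T^n(x,y)=(x+n\theta,\ y+2nx+n^2\theta),\qquad F^n(x,y,z)=(T^n(x,y),\ z+e(y)S_n(x)).
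\end{equation}
The map $T$ is a first return map of a Heisenberg nilflow, and is uniquely ergodic when $\theta$ is irrational \cite{Fu61}. The function $e(y)S_n(x)$ is the \textit{Weyl sums cocycle}. The questions above lead one to ask for which $\theta$ the map $F$ is ergodic.

The problem is critical in the same way as the planar random walk: the mean square of $S_n$ is exactly $n$, so the walk has about as many steps as there are unit squares available to it. Growth estimates alone do not even decide recurrence.\\

\paragraph*{\bf Earlier work} The study of the density of Weyl sums through $F$ is due to Forrest \cite{Fo96,Fo00}. He proved that $(S_n(x))_n$ is dense in $\C$ for almost every $x$, provided the partial quotients of $\theta$ satisfy $\sum 1/a_n<\infty$ and $|\theta-p/q|<q^{-4-\eps}$ infinitely often for some $\eps>0$. Fayad \cite{Fa06} proved that $F$ is ergodic for a residual set of $\theta$ of positive Hausdorff dimension. Greschonig, Nerurkar, and Voln\'y \cite{GNV07} also obtained ergodicity for a residual set, and showed that the cocycle is not a coboundary for any irrational $\theta$. These ergodicity results rely on very good rational approximations. To our knowledge, ergodicity has remained open both for Lebesgue typical $\theta$ and for every $\theta$ with bounded partial quotients, such as $\sqrt2$.\\

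\paragraph*{\bf Main results} For every irrational $\theta$ we establish the following:
\begin{enumerate}
\item \textit{Recurrence:} The Weyl sums cocycle is recurrent; see Proposition \ref{prop:recurrence}.
\item \textit{Shearing:} Near a typical return, the walk is displaced by a definite amount on a definite proportion of a short transverse segment; see Proposition \ref{prop:shear}.
\item \textit{Ergodicity:} The map $F$ is ergodic; see Theorem \ref{theo:main}.
\end{enumerate}

\subsection{Ergodicity.} If $\theta$ is rational then $T$, and hence $F$, is not ergodic. Our main result says that there is no other obstruction.

\begin{theorem}\label{theo:main}
For every irrational $\theta$, the map $F$ is ergodic with respect to Lebesgue measure on $\T^2\times\C$.
\end{theorem}

In terms of exponential sums this gives:

\begin{corollary}\label{cor:dense}
Let $\theta$ be irrational. For almost every $x\in\T$, the sequence $(S_n(x))_{n\geq0}$ is dense in $\C$ and, for all open disks $D,D'\subseteq\C$,
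\[
\lim_{N\to\infty}\frac{\#\{n<N\colon S_n(x)\in D\}}{\#\{n<N\colon S_n(x)\in D'\}}=\frac{\mathrm{Area}(D)}{\mathrm{Area}(D')}.
\]
\end{corollary}

\subsection{Shearing in infinite measure.} Our starting point is the approach of Arana--Herrera, Athreya, and Forni \cite{AAF25} to relative mixing on Heisenberg circle bundles, which follows Marcus \cite{Ma77}. The Heisenberg relations turn a displacement transverse to the dynamics into a displacement along the center, growing linearly in time. On a non-trivial Fourier mode of the center, this appears as a linear phase. We take this mechanism from \cite{AAF25}, but use none of the statements of that paper.

The function $e(y)$ is such a Fourier mode. Moving $x$ by $h$ multiplies the $k$-th step of the walk by $e(2kh)$, so that the walk bends. Instead of averaging the phase to get decay of correlations, we apply it at a time when the walk has closed up, and bend until the loop opens by an amount of order one. This produces a non-zero essential value. The rotational symmetry coming from the center then gives all of them. Chevallier and Conze \cite{CC} combine recurrence with the Lebesgue density theorem in a related way, for cocycles over rotations of $\T^2$.

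Two difficulties have to be overcome. First, return times are very sparse and we have no control over where they fall, so the shearing estimate must hold at all large times. We obtain it from a uniform bound on the order to which a Weyl sum can vanish. Second, recurrence has to be proved without any good rational approximations. For this we use points at which the walk turns around and retraces its path.\\

\paragraph*{\bf Organization} In \S\ref{sec:prelim} we record the Heisenberg relations and the classical results we need. In \S\ref{sec:recurrence} we prove recurrence, and in \S\ref{sec:shear} the shearing estimate; these two sections are independent. In \S\ref{sec:ergodic} we deduce Theorem \ref{theo:main} and its consequences.

\section{The Weyl sums cocycle}\label{sec:prelim}

From now on $\theta$ is irrational and $\mu$ is Lebesgue measure on $\T^2$. We write $\|t\|$ for the distance from $t\in\R$ to $\Z$, and
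\[
u_k=u_k(x):=e(k^2\theta+2kx).
\]
Unless otherwise stated, the constants implicit in $\lesssim$, $\gtrsim$, and $O(\cdot)$ are absolute.

\subsection{Heisenberg relations.} Let $X_h(x,y):=(x+h,y)$ and $R_t(x,y):=(x,y+t)$. By \eqref{eq:iterates},
\begin{equation}\label{eq:heis}
T^n\circ X_h=R_{2nh}\circ X_h\circ T^n,\qquad T^n\circ R_t=R_t\circ T^n.
\end{equation}
Since $u_{m+k}(x)=u_m(x)\,u_k(x+m\theta)$, we also have
\begin{equation}\label{eq:cocycle}
|S_{m+n}(x)-S_m(x)|=|S_n(x+m\theta)|.
\end{equation}

\subsection{Convergents.} Throughout, $a/q$ denotes a continued fraction convergent of $2\theta$, and $q'>q$ the denominator of the next one. We write
\[
\theta=\frac{a}{2q}+\beta,\qquad\text{so that}\qquad |2\beta|<\frac1{qq'}.
\]
We use the following form of the Hardy--Littlewood estimate, due to Fiedler, Jurkat, and K\"orner \cite[Theorem 6]{FJK77}.

\begin{theorem}\label{theo:HL}
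For every convergent $a/q$ of $2\theta$, every $m\geq1$, and every $x\in\T$,
\[
|S_m(x)|\lesssim m/\sqrt q+\sqrt q.
\]
\end{theorem}

\subsection{Essential values.} A number $z\in\C$ is an \textit{essential value} if, for every neighborhood $U$ of $z$ and every $B\subseteq\T^2$ of positive measure, there is $n\in\Z$ such that the cocycle at time $n$ takes values in $U$ on a subset of $B\cap T^{-n}B$ of positive measure. Denote the set of essential values by $E$. As $T$ is ergodic, the following results of Schmidt apply; see \cite[\S3 and \S5]{Sc77}, in particular Proposition 3.8 there.

\begin{theorem}\label{theo:schmidt}
The set $E$ is a closed subgroup of $\C$, and $F$ is ergodic if and only if $E=\C$. If $\mathcal K\subseteq\C$ is compact and disjoint from $E$, there is a set $B\subseteq\T^2$ of positive measure such that, for all $n\geq1$,
\[
\mu\big(B\cap T^{-n}B\cap\{(x,y)\colon e(y)S_n(x)\in\mathcal K\}\big)=0.
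\]
\end{theorem}

The next observation is standard in the study of this cocycle; compare \cite{Fo00,GNV07}.

\begin{lemma}\label{lem:dichotomy}
Either $E=\{0\}$ or $E=\C$.
\end{lemma}

\begin{proof}
The map $R_t$ preserves $\mu$, commutes with $T$, and multiplies the cocycle by $e(t)$. Thus $E$ is a subgroup invariant under all rotations. If it contains a circle of positive radius, it contains the difference set of that circle, which is a disk, and so equals $\C$.
\end{proof}

\section{Recurrence}\label{sec:recurrence}

We now show that the walk returns near its starting point. As in the recurrence criteria of Conze \cite{Co99} and Schmidt \cite{Sc98}, the idea is that a transient walk can only spend a bounded amount of time per unit of area. We contradict this by finding disks of radius $O(\sqrt N)$ that contain arbitrarily many stretches of the walk of length $N$.

\subsection{Crowded disks.} By an \textit{$N$-block} we mean a set of $N$ consecutive non-negative integers.

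\begin{lemma}\label{lem:crowd}
There is $C=C(\theta)\geq1$ with the following property. For every $k\geq1$ there are $A\geq1$, arbitrarily large integers $N$, and sets $\mathcal X_N\subseteq\T$ of measure at least $1/2$ such that, for every $x\in\mathcal X_N$, there are $k$ disjoint $N$-blocks in $[0,AN]$ on which $m\mapsto S_m(x)$ takes values in a single disk of radius $C\sqrt N$.
\end{lemma}

\begin{proof}
Suppose first that the ratios $q'/q$ are unbounded. In this case the walk goes around in circles. Choose a convergent with $q'/q\geq k^3$, let $N:=q$, and put $\xi:=2qx-qa/2$. The set $\mathcal X_N:=\{x\colon|1-e(\xi)|\geq1\}$ has measure $2/3$. Since $l^2\equiv-l$ modulo $2$,
\[
u_{j+lq}=u_j\,e(l\xi)\,e(2q\beta lj+q^2\beta l^2).
\]
For $0\leq l<k$ and $0\leq j<q$, the argument of the last factor is affine in $j$ and is $O(k^2q/q')$. Summation by parts and Theorem \ref{theo:HL} give
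\[
S_{(l+1)q}(x)-S_{lq}(x)=e(l\xi)S_q(x)+O(\sqrt q/k).
\]
Summing the geometric series, $|S_{lq}(x)|\lesssim\sqrt q$ for $l\leq k$ and $x\in\mathcal X_N$. By \eqref{eq:cocycle} and Theorem \ref{theo:HL}, the same bound holds for $S_m(x)$ for all $m\leq kq$. This proves the lemma with $A=k$.

Suppose now that the ratios $q'/q$ are bounded. For the rest of the proof, constants may depend on $\theta$. Theorem \ref{theo:HL}, applied with $q\leq m<q'$, gives $|S_m(x)|\leq C_0\sqrt m$ for all $m$ and $x$. For an integer $c$, define $d_c\in[-1/2,1/2)$ by
\[
(2c-1)\theta+2x\equiv 1/2+d_c\pmod 1.
\]
Every $L$-block contains some $c$ with $|d_c|\lesssim1/L$. Indeed, choose $q\leq L<q'$; the points $2c\theta$, for $q$ consecutive values of $c$, are $O(1/q)$-dense in $\T$.

If $d_c$ is small, the walk turns around at time $c$. More precisely, a direct computation gives $u_{c-1-j}=-u_{c+j}\,e(-(2j+1)d_c)$. Hence, for $0\leq l\leq c$, summation by parts shows that
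\begin{equation}\label{eq:retrace}
|S_{c+l}(x)-S_{c-l}(x)|=\bigg|\sum_{j=0}^{l-1}u_{c+j}\big(1-e(-(2j+1)d_c)\big)\bigg|\lesssim|d_c|\,l^{3/2}.
\end{equation}

We claim that for every $j\geq0$ there is an integer $A_j$ such that, for all $x$ and $N$, every $A_jN$-block contains $2^j$ disjoint $N$-blocks on which the walk stays in a single disk of radius $(C_0+2-2^{1-j})\sqrt N$. For $j=0$ take $A_0=1$.

Assume the claim for $j$, and let $A_{j+1}\geq3A_j$ be a large multiple of $3$. Given an $A_{j+1}N$-block, choose $c$ in its middle third with $|d_c|\lesssim1/(A_{j+1}N)$. Apply the claim to $\{c+1,\dots,c+A_jN\}$, and reflect the resulting $2^j$ blocks about $c$. This gives $2^{j+1}$ disjoint $N$-blocks inside the given block. By \eqref{eq:retrace}, the reflection changes the position of the walk by
\[
O\big(A_j^{3/2}\sqrt N/A_{j+1}\big),
\]
which is at most $2^{-j}\sqrt N$ if $A_{j+1}$ is large enough. The claim follows, and so does the lemma, with $\mathcal X_N=\T$.
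\end{proof}

\subsection{Main result.} We will use recurrence in the following form.

\begin{proposition}\label{prop:recurrence}
Let $B\subseteq\T^2$ have positive measure and let $n_0\geq1$ be an integer. Then there are $n\geq n_0$ and $(x,y)\in B\cap T^{-n}B$ such that $|S_n(x)|\leq1/2$.
\end{proposition}

\begin{proof}
Suppose not. Given $(x,y)\in\T^2$, call $m\geq0$ a \textit{visit} if $T^m(x,y)\in B$. By \eqref{eq:cocycle}, any two visits $m,m'$ with $|S_m(x)-S_{m'}(x)|\leq1/2$ satisfy $|m-m'|<n_0$. Thus, for every disk of radius $r\geq1$, there are $O(n_0r^2)$ visits $m$ with $S_m(x)$ in that disk.

Fix $k$, and let $A$ be as in Lemma \ref{lem:crowd}. By the ergodic theorem, for almost every $(x,y)$ the number of visits before time $L$ is $\mu(B)L+o(L)$. So, as $N\to\infty$, with probability tending to one every $N$-block in $[0,AN]$ contains at least $\mu(B)N/2$ visits. For a large $N$ provided by Lemma \ref{lem:crowd}, some point with this property lies in $\mathcal X_N\times\T$. For this point,
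\[
k\,\mu(B)N/2\lesssim n_0C^2N.
\]
As $k$ is arbitrary, this is a contradiction.
\end{proof}

\section{Shearing}\label{sec:shear}

We now study how the endpoint of the walk moves when $x$ is displaced. Fix $x\in\T$ and a large integer $n$. Let $a/q$ be the convergent determined by
\begin{equation}\label{eq:scale}
2q\leq n<2q',\qquad\text{and put}\qquad M:=n/q\geq2.
\end{equation}
Notice that $q\to\infty$ as $n\to\infty$. For a function $\psi$ of $s\in[0,1]$, and for $w\in\R$, define
\[
\Lambda(\psi):=\sum_{k=0}^{n-1}\psi(k/n)\,u_k,\qquad G(w):=S_n\Big(x+\frac w{2n}\Big).
\]
By \eqref{eq:heis}, the parameter $w$ is the central displacement accumulated at time $n$. We have
\begin{equation}\label{eq:derivatives}
G^{(j)}(w)=(2\pi i)^j\,\Lambda\big(s^je(ws)\big)\qquad\text{for all }j\geq0.
\end{equation}
Write $\|\psi\|_{C^2}$ for the $C^2$ norm on $[0,1]$. Summation by parts and Theorem \ref{theo:HL} give
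\begin{equation}\label{eq:upper}
|\Lambda(\psi)|\lesssim M\sqrt q\,\|\psi\|_{C^2}.
\end{equation}

The danger is that $G$ stays small on an interval and then grows so abruptly that it is of order one only on a negligible proportion of that interval. We rule this out by showing that, on the relevant scale, $G$ is close to a polynomial of bounded degree.

\subsection{Poisson summation.} Let $V$ be the space of $\psi\in C^2[0,1]$ with $\psi(0)=\psi(1)=0$. Put $\kappa:=2\beta nq$, so that $|\kappa|<2$. Define $\xi\in[0,1)$ by $\xi\equiv2qx-qa/2$ modulo $1$. For $b\in\Z$ let
\[
\phi_b(s):=\tfrac12\kappa s^2+(b+\xi)s,\qquad I_b(\psi):=\int_0^1\psi(s)\,e(M\phi_b(s))\,ds.
\]
For $|b|\geq4$ we have $|\phi_b'|\geq|b|/4$ on $[0,1]$. Two integrations by parts then give
\begin{equation}\label{eq:far}
|I_b(\psi)|\lesssim(M|b|)^{-2}\|\psi\|_{C^2}\qquad\text{for }\psi\in V\text{ and }|b|\geq4.
\end{equation}

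\begin{lemma}\label{lem:poisson}
There are complex numbers $\gamma_b$ of modulus one such that
\[
\Lambda(\psi)=M\sqrt q\,\sum_{b\in\Z}\gamma_b\,I_b(\psi)\qquad\text{for all }\psi\in V.
\]
\end{lemma}

\begin{proof}
The sequence $v_k:=e(ak(k+q)/2q)$ has period $q$, and
\[
u_k=v_k\,e\big(\beta k^2+(2x-a/2)k\big).
\]
As a function of $k$, the product $v_{k+j}\overline{v_k}$ is a constant times $e(ajk/q)$. Its sum over a period therefore vanishes unless $q$ divides $j$. It follows that
\[
v_k=q^{-1/2}\sum_{b\bmod q}\gamma_b\,e(bk/q)\qquad\text{with }|\gamma_b|=1.
\]
Insert this in $\Lambda(\psi)$, extend $\psi$ by zero, apply the Poisson summation formula in $k$, and substitute $k=ns$. This gives the stated formula with $2qx-qa/2$ in place of $\xi$. It remains to shift the index $b$.
\end{proof}

\subsection{Order of vanishing.} The next lemma holds for all $\theta$, $x$, and $n$ as above.

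\begin{lemma}\label{lem:jets}
There is an absolute integer $p\geq3$ such that
\[
J:=\max_{0\leq j\leq p}|\Lambda(s^j)|\gtrsim\sqrt q\,M^{-p}.
\]
\end{lemma}

\begin{proof}
It suffices to find a polynomial $P\in V$, with bounded degree and bounded coefficients, such that $|\sum_b\gamma_bI_b(P)|$ is bounded below by a constant times a fixed negative power of $M$.

Suppose first that $M$ is large. We remove the terms that may have stationary phase by means of the operators
\[
D_c\psi:=\frac{\psi'}{2\pi iM}+(c+\xi+\kappa s)\,\psi,\qquad c\in\Z.
\]
For $\psi\in V$ we have $I_b(D_b\psi)=0$, because the integrand is an exact derivative. As $D_c=D_b+(c-b)$, it follows that $I_b(D_c\psi)=(c-b)I_b(\psi)$.

Let $Z:=\{-6,\dots,3\}$ and $Q(b):=\prod_{c\in Z}(c-b)$. For an integer $r\geq12$, to be chosen below, put
\[
P_0:=s^r(1-s)^{r+1},\qquad P:=\Big(\prod_{c\in Z}D_c\Big)P_0.
\]
Each $D_c$ lowers the order of vanishing at the endpoints by at most one. Thus $P\in V$ and
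\begin{equation}\label{eq:killed}
\sum_{b\in\Z}\gamma_bI_b(P)=\sum_{b\notin Z}\gamma_b\,Q(b)\,I_b(P_0).
\end{equation}
The degree and the coefficients of $P$ are bounded in terms of $r$.

For $b\notin Z$ we have $|b|\geq4$, and we can integrate by parts $r+2$ times. The first non-zero boundary term comes from $s=0$ alone, and
\[
I_b(P_0)=\frac{r!}{(-2\pi iM(b+\xi))^{r+1}}+O_r\big((M|b|)^{-r-2}\big).
\]
For $b\notin Z$ with $b\neq4$,
\[
\frac{4+\xi}{|b+\xi|}\leq\min\Big\{\frac56,\ \frac5{|b|-1}\Big\}.
\]
We can therefore fix an absolute $r$ such that, for all $\xi\in[0,1)$,
\[
\sum_{b\notin Z,\ b\neq4}|Q(b)|\Big(\frac{4+\xi}{|b+\xi|}\Big)^{r+1}\leq\frac{|Q(4)|}2.
\]
The term $b=4$ then dominates, and the modulus of \eqref{eq:killed} is at least $c_1M^{-r-1}-C_1M^{-r-2}$ for absolute constants $c_1,C_1>0$. This settles the case $M\geq M_0:=\max\{2,2C_1/c_1\}$.

For $M\leq M_0$ we argue by compactness. Let $(M,\kappa,\xi,(\gamma_b)_b)$ range over the compact space
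\[
[2,M_0]\times[-2,2]\times[0,1]\times\{|\gamma|=1\}^{\Z}.
\]
By \eqref{eq:far}, the sum $\sum_b\gamma_bI_b(\psi)$ is continuous in these parameters for fixed $\psi\in V$, and continuous in $\psi\in V$ for fixed parameters. Suppose that, for some parameters, it vanishes on all polynomials in $V$. Then it vanishes on $V$. Hence the distribution $\sum_b\gamma_be(Mbs)$ vanishes on $(0,1)$. This distribution has period $1/M\leq1/2$, so it vanishes identically, contradicting $|\gamma_b|=1$.

Thus every point of the parameter space has a neighborhood on which, for some polynomial $P\in V$, the sum is bounded away from zero. Finitely many such neighborhoods cover the space.
\end{proof}

Fix this $p$ from now on. Let $\mathcal P$ be the Taylor polynomial of $G$ of degree $p$ at $0$, and put
\[
K:=\sup_{|w|\leq1}|G^{(p+1)}(w)|.
\]
By \eqref{eq:derivatives} and the equivalence of norms on polynomials of degree at most $p$, for $0<\rho\leq1$,
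\begin{equation}\label{eq:taylor}
\sup_{[0,\rho]}|\mathcal P|\gtrsim J\rho^p,\qquad\sup_{[0,\rho]}|G-\mathcal P|\leq K\rho^{p+1}.
\end{equation}

\subsection{Regular points.} Lemma \ref{lem:jets} will be enough when $M$ is at most a small power of $q$. To handle the remaining times, we discard a null set of points. Let
\[
\delta:=\frac1{6p(p+1)},\qquad\eps:=\frac\delta{10}.
\]

\begin{definition}
Let $q$ be the denominator of a convergent of $2\theta$. A point $x\in\T$ is \textit{$q$-regular} if
\[
\|4qx\|\geq2q^{-\eps}\qquad\text{and}\qquad|S_{2q}(x)|\geq q^{1/2-\eps}.
\]
\end{definition}

\begin{lemma}\label{lem:regular}
Almost every $x\in\T$ is $q$-regular for all but finitely many convergents.
\end{lemma}

\begin{proof}
The first condition fails on a set of measure at most $4q^{-\eps}$. For the second, take $n=2q$, so that $M=2$. For every $x$, Lemma \ref{lem:jets} and \eqref{eq:upper} give $J\gtrsim\sqrt q$ and $K\lesssim\sqrt q$.

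Let $\rho:=q^{-\eps/(p+1)}$. If $w\in[0,\rho]$ and $|G(w)|<q^{1/2-\eps}=\sqrt q\,\rho^{p+1}$, then \eqref{eq:taylor} gives
\[
|\mathcal P(w)|\lesssim\rho\,\sup_{[0,\rho]}|\mathcal P|.
\]
By the Remez inequality \cite[\S5.1]{BE95}, such $w$ form a proportion $O(\rho^{1/p})$ of $[0,\rho]$. Covering $\T$ by intervals of length $\rho/2n$, we see that the second condition fails on a set of measure $O(\rho^{1/p})$.

The denominators $q$ grow at least exponentially, so the Borel--Cantelli lemma applies.
\end{proof}

\begin{lemma}\label{lem:control}
Suppose that $q$ is larger than an absolute constant, and that $x$ and $x+n\theta$ are both $q$-regular. Then
\[
J\gtrsim q^{1/3}\qquad\text{and}\qquad K\lesssim q^{1/(6p)}J.
\]
\end{lemma}

\begin{proof}
If $M\leq q^\delta$, Lemma \ref{lem:jets} and \eqref{eq:upper} give $J\gtrsim q^{1/2-p\delta}$ and $K\lesssim M^{p+1}J$, as required.

Assume from now on that $M>q^\delta=q^{10\eps}$. Modulo $1$,
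\[
2\xi\equiv4qx\qquad\text{and}\qquad2(\xi+\kappa)\equiv4q(x+n\theta).
\]
Regularity therefore implies
\begin{equation}\label{eq:ends}
|\phi_b'(0)|\geq q^{-\eps}\quad\text{and}\quad|\phi_b'(1)|\geq q^{-\eps}\qquad\text{for all }b\in\Z.
\end{equation}
Every $\psi\in C^2[0,1]$ is the sum of an affine function and an element of $V$. Since $|\Lambda(1)|$ and $|\Lambda(s)|$ are at most $J$,
\begin{equation}\label{eq:reduce}
|\Lambda(\psi)|\lesssim(J+W)\|\psi\|_{C^2},\qquad\text{where}\quad W:=\sup_{\chi\in V,\ \|\chi\|_{C^2}\leq1}|\Lambda(\chi)|.
\end{equation}
In particular $K\lesssim J+W$. We consider two cases.

\smallskip
\textit{Case 1: no $\phi_b'$ vanishes on $[0,1]$.} As $\phi_b'$ is affine, \eqref{eq:ends} gives $|\phi_b'|\geq q^{-\eps}$ on $[0,1]$. For $|b|\leq3$ and $\psi\in V$, two integrations by parts yield $|I_b(\psi)|\lesssim q^{4\eps}M^{-2}\|\psi\|_{C^2}$. Together with \eqref{eq:far} and Lemma \ref{lem:poisson}, this shows that
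\[
W\lesssim q^{1/2+4\eps}/M\leq q^{1/2-6\eps}.
\]

To bound $J$ from below, we shift the sum by $2q$. We have $u_{k+2q}=\omega(k/n)\,u_k$, where $\omega(s)$ is a constant of modulus one times $e(2\kappa s)$. Abbreviate $S_m:=S_m(x)$. Since $\Lambda(1-s)=\frac1n\sum_{m=1}^nS_m$, we get
\[
\Lambda\big((1-s)\omega\big)=\frac1n\sum_{m=1}^n(S_{m+2q}-S_{2q})=\Lambda(1-s)-S_{2q}+\frac1n\sum_{j=1}^{2q}(S_{n+j}-S_j).
\]
By \eqref{eq:cocycle} and Theorem \ref{theo:HL}, each term of the last sum is $S_n+O(\sqrt q)$, and $|S_n|\leq J$. Using regularity and \eqref{eq:reduce},
\[
q^{1/2-\eps}\leq|S_{2q}|\lesssim J+W+\sqrt q/M\lesssim J+q^{1/2-6\eps}.
\]
For large $q$ this forces $J\gtrsim q^{1/2-\eps}$. Hence $W\lesssim J$ and $K\lesssim J$.

\smallskip
\textit{Case 2: some $\phi_b'$ vanishes at a point $s_b\in[0,1]$.} Call such an index $b$ stationary. As $|\kappa|<2$, there are at most two stationary indices, and if there are two then their points $s_b$ are more than $1/2$ apart. By \eqref{eq:ends}, we have $|\kappa|\geq2q^{-\eps}$, and each $s_b$ is at distance at least $q^{-\eps}/2$ from $\{0,1\}$.

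Let $\psi\in V$ with $\|\psi\|_{C^2}\leq1$. For a stationary $b$, write $\psi=\psi(s_b)+(s-s_b)\psi_1$, where $\|\psi_1\|_{C^1}\lesssim1$. Since $\phi_b'=\kappa(s-s_b)$, one integration by parts shows that the second summand contributes $O(1/(M|\kappa|))$ to $I_b(\psi)$. The first contributes $\psi(s_b)$ times a Fresnel integral, whose two missing tails are $O(q^\eps/M)$ by \eqref{eq:ends}. Thus
\[
I_b(\psi)=\zeta_b\,(M|\kappa|)^{-1/2}\,\psi(s_b)+O(q^\eps/M),
\]
where $|\zeta_b|=1$ and $\zeta_b$ does not depend on $\psi$. For the other indices with $|b|\leq3$, the derivative $\phi_b'$ is monotone and at least $q^{-\eps}$ in modulus, so $I_b(\psi)=O(q^\eps/M)$. By \eqref{eq:far} and Lemma \ref{lem:poisson},
\begin{equation}\label{eq:stationary}
\Lambda(\psi)=H\sum_{b\text{ stationary}}\gamma_b\zeta_b\,\psi(s_b)+O(q^{1/2+\eps}),\qquad H:=\sqrt{qM/|\kappa|}\gtrsim q^{1/2+5\eps}.
\end{equation}
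In particular $W\lesssim H$.

Fix a stationary $b$. Let $P:=s(1-s)$ if it is the only one, and $P:=s(1-s)(s-s_{b'})$ if there is another one $b'$. Then $|P(s_b)|\gtrsim q^{-\eps}$. As $p\geq3$, \eqref{eq:stationary} gives $J\gtrsim|\Lambda(P)|\gtrsim Hq^{-\eps}$ for large $q$. Hence $J\gtrsim q^{1/2}$ and $K\lesssim J+W\lesssim q^\eps J$.
\end{proof}

\subsection{Main result.} We can now open up a closed loop. Let $\tau:=1/(8p^2)$.

\begin{proposition}\label{prop:shear}
For every $\eta>0$ there is $n_1=n_1(\theta,\eta)$ with the following property. Let $n\geq n_1$ and let $q$ be given by \eqref{eq:scale}. Suppose that $x$ and $x+n\theta$ are $q$-regular and that $|S_n(x)|\leq1/2$. Then there is $w_0\in(0,\eta)$ such that
\[
1\leq\Big|S_n\Big(x+\frac w{2n}\Big)\Big|\leq3\qquad\text{for all }w\in[(1-\tau)w_0,\ w_0].
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:control}, $J\to\infty$ as $n\to\infty$, uniformly in $x$, and $K\lesssim J^{1+1/(2p)}$. Since $|\mathcal P(0)|\leq1/2$, the first inequality in \eqref{eq:taylor} shows that there is a least $w_0>0$ with $|\mathcal P(w_0)|=2$, and that $w_0\lesssim J^{-1/p}$. The second inequality gives
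\[
\sup_{[0,w_0]}|G-\mathcal P|\lesssim J^{1+1/(2p)}\,J^{-(p+1)/p}=J^{-1/(2p)}.
\]
For large $n$ this supremum is at most $1/2$, and $w_0<\eta$.

On $[0,w_0]$ we have $|\mathcal P|\leq2$, so Markov's inequality for polynomials \cite[\S5.1]{BE95} gives $|\mathcal P'|\leq4p^2/w_0$ there. Hence $3/2\leq|\mathcal P|\leq2$ on $[(1-\tau)w_0,w_0]$, and the proposition follows.
\end{proof}

\section{Ergodicity}\label{sec:ergodic}

We now combine recurrence and shearing. The rectangles that appear below are very eccentric, so we need the strong density theorem of Saks \cite[Chapter IV]{Sa37}: almost every point of a measurable planar set is a density point with respect to axis-parallel rectangles whose diameters tend to zero.

\subsection{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Theorem \ref{theo:schmidt} and Lemma \ref{lem:dichotomy}, it suffices to rule out $E=\{0\}$. Suppose that $E=\{0\}$. Applying Theorem \ref{theo:schmidt} to the annulus $\{1\leq|z|\leq3\}$, we find a set $B$ of positive measure such that
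\begin{equation}\label{eq:forbidden}
\mu\big(B\cap T^{-n}B\cap\{(x,y)\colon1\leq|S_n(x)|\leq3\}\big)=0\qquad\text{for all }n\geq1.
\end{equation}
By Lemma \ref{lem:regular} and the strong density theorem, there are $q_0\geq1$, $\eta\in(0,1/10)$, and a set $B'\subseteq B$ of positive measure such that every $(x,y)\in B'$ satisfies the following:
\begin{enumerate}
\item The point $x$ is $q$-regular for all convergents with $q\geq q_0$.
\item For every axis-parallel rectangle $\Pi$ centered at $(x,y)$ with sides at most $4\eta$,
\[
\mu(\Pi\setminus B)\leq\frac\tau{32}\,\mu(\Pi).
\]
\end{enumerate}

Proposition \ref{prop:recurrence} provides an arbitrarily large $n$ and a point $(x,y)\in B'$ with $T^n(x,y)\in B'$ and $|S_n(x)|\leq1/2$. We take $n\geq n_1(\theta,\eta)$, and so large that the denominator in \eqref{eq:scale} is at least $q_0$. Let $w_0$ be given by Proposition \ref{prop:shear}, put $h_0:=w_0/2n$, and consider the rectangle
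\[
\Delta:=\{(x+h,y+t)\colon(1-\tau)h_0\leq h\leq h_0,\ 0\leq t\leq w_0\}.
\]
It has area $\tau h_0w_0$, and $1\leq|S_n|\leq3$ on it.

By the Heisenberg relations \eqref{eq:heis},
\[
T^n(x+h,y+t)=T^n(x,y)+(h,\ t+2nh).
\]
Hence $\Delta$ and $T^n\Delta$ lie in the rectangles with sides $2h_0$ and $4w_0$ centered at $(x,y)$ and $T^n(x,y)$, respectively. Both centers belong to $B'$, and both rectangles have area $8h_0w_0$. Property (2) gives
\[
\mu(\Delta\setminus B)+\mu(\Delta\setminus T^{-n}B)\leq2\cdot\frac\tau{32}\cdot8h_0w_0=\frac12\,\mu(\Delta).
\]
Thus $\Delta\cap B\cap T^{-n}B$ has positive measure, contradicting \eqref{eq:forbidden}.
\end{proof}

\subsection{Applications.}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
The map $F$ is invertible and ergodic on a non-atomic space, hence conservative. Apply Hopf's ratio ergodic theorem \cite[\S2.2]{Aa97} to the indicator functions of the sets $\T^2\times D$, where $D$ ranges over the disks with rational center and radius. For almost every $(x,y,z)$, the sequence $z+e(y)S_n(x)$ then visits each of these disks infinitely often and satisfies the ratio limit for each pair of them. Approximating from inside and outside, the same holds for all open disks.

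By Fubini's theorem, for almost every $x$ there is a pair $(y,z)$ with this property. Since $\zeta\mapsto z+e(y)\zeta$ is an isometry of $\C$, the conclusion holds for $S_n(x)$ itself.
\end{proof}

Passing to factors gives a cocycle of planar isometries over a rotation, and a real cocycle over $T$.

\begin{corollary}
For every irrational $\theta$, the following maps of $\T\times\C$ and $\T^2\times\R$ are ergodic with respect to Lebesgue measure:
\[
(x,\zeta)\mapsto\big(x+\theta,\ e(-2x-\theta)(\zeta+1)\big),\qquad(x,y,t)\mapsto\big(T(x,y),\ t+\cos2\pi y\big).
\]
\end{corollary}

\begin{proof}
Invariant sets of these maps pull back to $F$-invariant sets under $(x,y,z)\mapsto(x,e(-y)z)$ and $(x,y,z)\mapsto(x,y,\operatorname{Re}z)$, respectively. In both cases a set is null if and only if its preimage is.
\end{proof}

Our proof of recurrence is by contradiction and gives no rate. It also uses symmetries that are particular to degree two.

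\begin{question}
For almost every $(\theta,x)$, does the number of $n<N$ with $|S_n(x)|\leq1$ behave as it does for the planar random walk, where it is typically of order $\log N$?
\end{question}

\begin{question}
For $d\geq3$ and almost every $(x_1,\dots,x_d)\in\T^d$, are the sums $\sum_{k<n}e(x_1k+\dots+x_dk^d)$ dense in $\C$?
\end{question}

\begin{thebibliography}{GNV07}

\bibitem[Aa97]{Aa97} J.~Aaronson, \textit{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.

\bibitem[AAF25]{AAF25} F.~Arana--Herrera, J.~Athreya, and G.~Forni, \textit{Heisenberg translation flows}, arXiv:2509.21803 (2025).

\bibitem[BE95]{BE95} P.~Borwein and T.~Erd\'elyi, \textit{Polynomials and polynomial inequalities}, Grad. Texts in Math. 161, Springer, 1995.

\bibitem[BG88]{BG88} M.~V. Berry and J.~Goldberg, \textit{Renormalisation of curlicues}, Nonlinearity \textbf{1} (1988).

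\bibitem[CC]{CC} N.~Chevallier and J.-P. Conze, \textit{Ergodicity of cocycles over 2-dimensional rotations}, preprint.

\bibitem[Co99]{Co99} J.-P. Conze, \textit{Sur un crit\`ere de r\'ecurrence en dimension 2 pour les marches stationnaires, applications}, Ergodic Theory Dynam. Systems \textbf{19} (1999).

\bibitem[Fa06]{Fa06} B.~Fayad, \textit{On the ergodicity of the Weyl sums cocycle}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem[FJK77]{FJK77} H.~Fiedler, W.~Jurkat, and O.~K\"orner, \textit{Asymptotic expansions of finite theta series}, Acta Arith. \textbf{32} (1977).

\bibitem[Fo96]{Fo96} A.~H. Forrest, \textit{The limit points of Weyl sums and other continuous cocycles}, J. London Math. Soc. (2) \textbf{54} (1996).

\bibitem[Fo00]{Fo00} A.~H. Forrest, \textit{Symmetric cocycles and classical exponential sums}, Colloq. Math. \textbf{84/85} (2000).

\bibitem[Fu61]{Fu61} H.~Furstenberg, \textit{Strict ergodicity and transformation of the torus}, Amer. J. Math. \textbf{83} (1961).

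\bibitem[GNV07]{GNV07} G.~Greschonig, M.~Nerurkar, and D.~Voln\'y, \textit{On the ergodicity of Weyl sum cocycles}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem[HL14]{HL14} G.~H. Hardy and J.~E. Littlewood, \textit{Some problems of Diophantine approximation. II. The trigonometrical series associated with the elliptic $\vartheta$-functions}, Acta Math. \textbf{37} (1914).

\bibitem[Ma77]{Ma77} B.~Marcus, \textit{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. (2) \textbf{105} (1977).

\bibitem[Sa37]{Sa37} S.~Saks, \textit{Theory of the integral}, 2nd ed., Monografie Matematyczne 7, 1937.

\bibitem[Sc77]{Sc77} K.~Schmidt, \textit{Cocycles on ergodic transformation groups}, Macmillan Lectures in Mathematics 1, Macmillan of India, 1977.

\bibitem[Sc98]{Sc98} K.~Schmidt, \textit{On joint recurrence}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{327} (1998).

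\end{thebibliography}

\end{document}
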